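\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\Alg}{\mathfrak{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hank}{Hank}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\title[Iterated commutators admit no $C^*$-algebra of symbols]{Multi-parameter Iterated Commutators Admit No $C^*$-algebra of Symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

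\begin{document}

\begin{abstract}
We prove that, in two or more parameters, the space of symbols of bounded iterated Hilbert or Riesz commutators is not a quotient of any $C^*$-algebra. On the dual side, the weak product $H^2\odot H^2$ of the bidisc does not embed in any noncommutative $L^1$ space. Hence the recently disproved Nehari theorem on the bidisc cannot be restored by another linear notion of bounded symbol, scalar or operator valued, and no square function describes the weak product. The proof rests on a new inequality for percolation on trees with coefficients in noncommutative $L^1$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{DO}, L. Dalenc and Y. Ou proved that arbitrary Calder\'on-Zygmund operators $T_j$ on $\R^{d_j}$ satisfy the upper bound
\[
\|[\ldots[[M_b,T_1],T_2]\ldots,T_t]\|_{L^2\to L^2}\lesssim\|b\|_{BMO_{prod}}.
\]
For two Hilbert transforms this is due to S. Ferguson and C. Sadosky \cite{FeS}. The reverse inequality was asserted for Hilbert transforms in \cite{FL,LT} and for Riesz transforms in \cite{LPPW}. I. Holmes, S. Treil and A. Volberg \cite{HTV} found a gap in the argument, and very recently A. Limani, K.-M. Perfekt and E. Rydhe \cite{LPR} showed that the statement for Hilbert transforms is false. Other counterexamples were given by T. Ma, Y. Lu and C. Zu \cite{MLZ} and by K. Domelevo, S. Petermichl and A. Volberg \cite{DPV1,DPV2}.

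These examples show that one particular description of the symbols is wrong. They leave open whether it can be corrected. In one parameter, the classical descriptions share a common form. Nehari's theorem \cite{N} produces every bounded Hankel form from a function in $L^\infty$. By \cite{CRW,FS}, the symbols of bounded Riesz commutators are the sums $\phi_0+\sum_kR_k\phi_k$ with $\phi_k\in L^\infty$. For Hankel forms with operator entries, where the usual $BMO$ conditions no longer suffice, Page's theorem \cite{P} still provides a symbol in $L^\infty(\T;B(\ell^2))$.

Let us say that a normed space $Y$ is a \emph{quotient} of a normed space $\Alg$ if there is a linear surjection $Q:\Alg\to Y$ with
\[
\|y\|_Y\approx\inf\{\|a\|_{\Alg}:Qa=y\},\qquad y\in Y.
\]
Each of the three results above exhibits a space of symbols as a quotient of a $C^*$-algebra. Product $BMO$ is such a quotient as well. We show that no theorem of this form holds for iterated commutators, whatever the algebra and whatever the map $Q$.

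We first fix the spaces. Let $\Pol(\T^t)$ be the analytic polynomials in $t$ variables. For $\beta\in H^2(\T^t)$ put $\Gamma_\beta(f,g)=\int fg\bar\beta$, and let $\Hank_t$ be the Banach space of those forms $\Gamma_\beta$ that are bounded on $H^2\times H^2$. It is the dual of $\Pol(\T^t)$ under the weak product norm
\[
\|h\|_\odot=\inf\Big\{\sum_{k=1}^K\|f_k\|_2\|g_k\|_2:\ h=\sum_{k=1}^Kf_kg_k,\ f_k,g_k\in\Pol(\T^t)\Big\}.
\]

For $1\le j\le t$, let $\mathcal T_j$ be a finite family of Fourier multiplier operators on $\R^{d_j}$, with multipliers that are smooth off the origin and positively homogeneous of degree $0$. We assume that each family contains a multiplier that is not even. The Hilbert transform and the Riesz transforms are the main examples. For a tempered distribution $b$ set
\[
\|b\|_\B=\max_{T_j\in\mathcal T_j}\|[\ldots[[M_b,T_1],T_2]\ldots,T_t]\|_{L^2\to L^2}.
\]
Here the commutator is understood as a bilinear form on Schwartz functions whose spectra are compact and avoid the subspaces $\{\xi_j=0\}$. Let $\B$ be the space of all $b$ with $\|b\|_\B<\infty$, modulo those with $\|b\|_\B=0$. Our main result is as follows.

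\begin{thm}\label{main}
Let $t\ge2$. Then neither $\Hank_t$ nor $\B$ is a quotient of a $C^*$-algebra.
\end{thm}

It follows from a finite-dimensional statement about the weak product.

\begin{thm}\label{weak}
Let $t\ge2$. For every $K$ there is a finite-dimensional subspace $E\subset\Pol(\T^t)$ with the following property. No linear map $J$ from $E$ into the predual of a von Neumann algebra satisfies
\[
\|h\|_\odot\le\|Jh\|\le K\|h\|_\odot,\qquad h\in E.
\]
\end{thm}

The failure of Nehari's theorem on the bidisc is the special case in which $J$ is the inclusion into $L^1(\T^2)$. The next corollary lists some natural repairs that are now excluded. We write $S^1$ for the trace class.

\begin{cor}\label{cor}
Let $t\ge 2$ and let $\mu$ be a $\sigma$-finite measure.
\begin{enumerate}
\item[(a)] Neither $\Hank_t$ nor $\B$ is a quotient of $L^\infty(\mu;\ell^2)$, of product $BMO$ in any number of parameters, of $B(\ell^2)$, or of the space of bounded Hankel operators in one variable with operator entries.
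\item[(b)] No linear map $U:\Pol(\T^t)\to L^1(\mu;S^1)$ satisfies $\|h\|_\odot\approx\int\|Uh\|_{S^1}\,d\mu$.
\end{enumerate}
\end{cor}

By (a), the symbols have no Fefferman-Stein decomposition with respect to any family of linear operators, and no linear change of symbol turns $\B$ into product $BMO$. By (b), the weak product is not characterized by the $L^1$ norms of a system of singular integrals, or of a square function with scalar or matrix values. These results are negative: we do not give an intrinsic description of $\B$. Characterizations by maximal functions are not excluded, and families consisting only of even multipliers are not treated.

The main tool is a comparison inequality for two random sets of leaves of a tree, Theorem \ref{perc}. Roughly, in an $L^1$ space, stronger correlation between the summands of a random sum produces more overlap, and so a smaller norm. We prove a version of this in every noncommutative $L^1$ space, and then show that the weak product behaves in the opposite way. We select small cells of $\T^2$ at each vertex of a binary tree. If the cells are selected in whole diagonal strips, the weak product norm is large. If they are selected independently, it is small.

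Several ingredients come from earlier work. The tree with two opposite orders appears in \cite{LPR,DPV1,DPV2}, and we use the model with diagonal strips on a product of circles from \cite{DPV2}. Our estimate for the strips adapts the induction with two weights of \cite[Lemmas 2.5 and 2.6]{MLZ}. The percolation inequality is modelled on R. Lyons' capacity theorem \cite{L} and on its proof by ordering the leaves \cite{BPP}. What is new is the noncommutative inequality, the factorization for independent cells, and the comparison of the two selections.

Section 2 contains background on weak products and noncommutative $L^1$ spaces. The percolation inequality is proved in Section 3, Theorem \ref{weak} in Section 4, and Theorem \ref{main} and its corollary in Section 5.

\section{Preliminaries}

All tori carry normalized Haar measure.

\subsection{Weak products on ordered tori}

Let $V$ be a finite set with two total orders $<_1$ and $<_2$, and let $G_V=\T^V\times\T^V$, with points $(z,w)$. We call $\alpha\in\Z^V$ \emph{nonnegative} for an order if $\alpha=0$ or its last nonzero entry in that order is positive. A character $z^\alpha w^\beta$ is \emph{analytic} if $\alpha$ is nonnegative for $<_1$ and $\beta$ is nonnegative for $<_2$. The analytic characters span an algebra $\Pol(G_V)$, whose closure in $L^2$ is $H^2(G_V)$. We define $\|h\|_\odot$ and $\Gamma_b$ as before. When $V$ is a single point we recover the bidisc.

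The following facts hold on $G_V$ and on $\T^t$. Since $\|h\|_1\le\|h\|_\odot\le\|h\|_2$, the norm $\|\cdot\|_\odot$ extends continuously to $H^2$. Approximation by Fej\'er means gives
\begin{equation}\label{basic}
\|fg\|_\odot\le\|f\|_2\|g\|_2,\qquad\Big|\int h\bar b\Big|\le\|\Gamma_b\|\,\|h\|_\odot
\end{equation}
for $f,h,b\in H^2$ and $g\in H^2\cap L^\infty$. Rotations are isometries for $\|\cdot\|_\odot$, so Fej\'er means are contractions. Composing a norming functional with Fej\'er means, we obtain
\begin{equation}\label{norming}
\|h\|_\odot=\sup\Big\{\Big|\int h\bar b\Big|:\ b\in\Pol,\ \|\Gamma_b\|\le1\Big\},\qquad h\in\Pol.
\end{equation}

We pass from $G_V$ to the bidisc by a lacunary substitution, as in \cite{B,DPV2}. Let $r=|V|$, and let $i_1(v),i_2(v)\in\{0,\dots,r-1\}$ be the positions of $v$ in the two orders. Define $\Phi_N:\T^2\to G_V$ by
\[
z_v=z^{N^{i_1(v)}},\qquad w_v=w^{N^{i_2(v)}}.
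\]

\begin{lem}\label{transfer}
Let $h\in\Pol(G_V)$. Then $h\circ\Phi_N\in\Pol(\T^2)$ for large $N$, and $\|h\circ\Phi_N\|_\odot\to\|h\|_\odot$ as $N\to\infty$.
\end{lem}

\begin{proof}
On frequencies, $\Phi_N$ acts by the homomorphism
\[
\varphi(\alpha,\beta)=\Big(\sum_v\alpha_vN^{i_1(v)},\ \sum_v\beta_vN^{i_2(v)}\Big).
\]
On a given finite set of analytic frequencies, $\varphi$ is injective with values in $\Z_{\ge0}^2$ once $N$ is large. So any factorization of $h$ by polynomials transfers with the same norms, and $\limsup\|h\circ\Phi_N\|_\odot\le\|h\|_\odot$. By (\ref{norming}), it remains to prove
\begin{equation}\label{upper}
\limsup_{N\to\infty}\|\Gamma_{b\circ\Phi_N}\|\le\|\Gamma_b\|,\qquad b\in\Pol(G_V).
\end{equation}

We use random systems of digits, as in \cite[Lemma 2.6]{MLZ}. Let $\Omega\subset\Z^V\times\Z^V$ be the following product set. In the last coordinate of each order the factor is $\Z$. In each other coordinate it is an interval of $N$ consecutive integers containing $0$, chosen uniformly and independently. Then $\varphi$ maps each of $\Omega$ and $-\Omega$ bijectively onto $\Z^2$. All digits except the last have modulus less than $N$, so the preimages of points of $\Z^2_{\ge0}$ are analytic.

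Given $f,g\in\Pol(\T^2)$, lift $f$ to $F$ with spectrum in $\Omega$, and $g$ to $G$ with spectrum in $-\Omega$. Then $F,G\in\Pol(G_V)$ have the same $L^2$ norms as $f,g$. Let $\tilde m\in\Omega$ be the lift of $m\in\Z^2$. We have
\[
\Gamma_{b\circ\Phi_N}(f,g)=\sum_\zeta\overline{\hat b(\zeta)}\sum_m\hat f(m)\hat g(\varphi(\zeta)-m),
\]
and $\Gamma_b(F,G)$ is the same sum restricted to $\tilde m-\zeta\in\Omega$.

Let $D$ bound the moduli of the entries of all $\zeta$ in the spectrum of $b$. Call $m$ \emph{bad} if some digit of $\tilde m$ is among the first $D$ or last $D$ elements of its interval. Only bad $m$ contribute to the difference of the two sums. The residue modulo $N$ of a digit is determined by $m$ and the earlier intervals, so the position of the digit in its own interval is uniformly distributed. Thus each $m$ is bad with probability at most $4rD/N$. For some $\Omega$, therefore, $\sum_{m\text{ bad}}|\hat f(m)|^2\le(4rD/N)\|f\|_2^2$, and
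\[
|\Gamma_{b\circ\Phi_N}(f,g)|\le\Big(\|\Gamma_b\|+\|\hat b\|_{\ell^1}(4rD/N)^{1/2}\Big)\|f\|_2\|g\|_2.
\]
This proves (\ref{upper}).
\end{proof}

\subsection{Noncommutative $L^1$ spaces}

Let $\M$ be a von Neumann algebra with a normal faithful finite trace $\tr$. Then $L^p(\M)$ is the completion of $\M$ under $\|x\|_p=(\tr|x|^p)^{1/p}$. We will use that $\tr(ab)\ge0$ for $a,b\ge0$, and that $0\le a\le b$ implies $a^{1/2}\le b^{1/2}$. General preduals reduce to this case by Haagerup's theorem \cite[Theorem 3.1]{HJX}.

\begin{thm}\label{reduction}
The predual of a $\sigma$-finite von Neumann algebra embeds isometrically in a Banach space which is the closure of an increasing union of subspaces, each isometric to $L^1(\M_k)$ for a von Neumann algebra $\M_k$ with a normal faithful finite trace.
\end{thm}

Finitely many normal functionals on a von Neumann algebra are supported in a common $\sigma$-finite corner. Hence a continuous inequality between the norms of finitely many linear combinations holds in every predual, provided it holds in $L^1(\M)$ for bounded elements of algebras $\M$ with finite trace.

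\section{Proof of the percolation inequality}

In this section we establish the property of noncommutative $L^1$ that the weak product will violate.

Consider a finite rooted tree with set of leaves $\Lambda$. Keep each edge independently with a positive probability, which may depend on the edge. Let $S\subset\Lambda$ be the set of leaves that remain connected to the root, and put $\pi_\tau=\PP(\tau\in S)$. We call $(S,\widetilde S)$ an \emph{admissible pair} if $\widetilde S$ is any random subset of $\Lambda$ such that
\begin{equation}\label{adm}
\PP(\tau\in\widetilde S)=\pi_\tau,\qquad\PP(\tau,\tau'\in\widetilde S)\le\PP(\tau,\tau'\in S)\qquad(\tau,\tau'\in\Lambda).
\end{equation}
Given vectors $(x_\tau)_{\tau\in\Lambda}$ in a normed space, write
\[
A=\sum_\tau\pi_\tau\|x_\tau\|,\qquad\Rad(S)=\E\Big\|\sum_{\tau\in S}\eps_\tau x_\tau\Big\|,
\]
where the $\eps_\tau$ are independent uniform signs, independent of the random set. Define $\Rad(\widetilde S)$ in the same way. Both quantities are at most $A$.

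\begin{thm}\label{perc}
For every admissible pair, and all vectors $x_\tau$ in the predual of a von Neumann algebra,
\[
\Rad(S)\le6\,A^{8/9}\,\Rad(\widetilde S)^{1/9}.
\]
\end{thm}

We need two lemmas, in which $\M$ has a normal faithful finite trace. The first converts a pairing between $L^1$ and $\M$ into an inner product of two positive elements of $L^2$. Positivity is what will let us use the entrywise hypothesis (\ref{adm}).

\begin{lem}\label{single}
Let $x,b,\rho\in\M$ be self-adjoint, with $\|b\|\le1$ and $-\rho\le x\le\rho$. Put $\eta=|b|\,|x|^{1/2}\,|b|$. Then for $0<\delta\le1$,
\[
\tr(bx)\le2\delta\|x\|_1+2\delta^{-5/4}\|x\|_1^{1/2}\big(\tr(\eta\rho^{1/2})\big)^{1/2}.
\]
\end{lem}

\begin{proof}
By adding a small multiple of the identity and passing to the limit, we may assume that $\rho$ is invertible. We first find $p\in\M$ with
\begin{equation}\label{p}
0\le p\le|x|,\qquad\delta p\le\rho,\qquad\pm x\le2\delta|x|+2\delta^{-1}p.
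\end{equation}
Put $\Sigma=|x|+\rho$, $s=\Sigma^{-1/2}|x|\Sigma^{-1/2}$ and $y=\Sigma^{-1/2}x\Sigma^{-1/2}$. Then $\pm y\le s$ and $\pm y\le1-s$. Let $e$ be the spectral projection of $s$ for $[0,(1+\delta)^{-1}]$, and let $e'=1-e$. Thus $\delta se\le1-s$ and $(1-s)e'\le\delta se'$. It follows that
\[
\pm eye\le se,\qquad\pm e'ye'\le\delta se'.
\]
For the off-diagonal part take $a_\pm=\delta^{-1/2}e\pm\delta^{1/2}e'$. We have
\[
2(eye'+e'ye)=a_+ya_+-a_-ya_-,\qquad a_\pm sa_\pm=\delta^{-1}se+\delta se',
\]
so $\pm(eye'+e'ye)\le\delta^{-1}se+\delta se'$. Adding the three estimates gives $\pm y\le2\delta s+2\delta^{-1}se$. Hence $p=\Sigma^{1/2}se\Sigma^{1/2}$ satisfies (\ref{p}).

Splitting $b$ into its positive and negative parts, we get from (\ref{p}) that
\[
\tr(bx)\le2\delta\|x\|_1+2\delta^{-1}\tr(|b|p).
\]
By the Cauchy-Schwarz inequality,
\[
\tr(|b|p)=\tr\big(p^{1/4}|b|p^{1/4}\cdot p^{1/2}\big)\le\big(\tr(|b|p^{1/2}|b|\,p^{1/2})\big)^{1/2}(\tr p)^{1/2}.
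\]
In the first trace on the right, use $p^{1/2}\le|x|^{1/2}$ for the first occurrence and $p^{1/2}\le\delta^{-1/2}\rho^{1/2}$ for the second. Since $\tr p\le\|x\|_1$, the lemma follows.
\end{proof}

The second lemma lets us replace random weights on $S$ by deterministic ones.

\begin{lem}\label{doob}
Let $\eta_\tau\in\M$ be positive elements that depend on the outcome of the percolation, with $\eta_\tau=0$ when $\tau\notin S$. Put $\bar\eta_\tau=\E[\eta_\tau\mid\tau\in S]$. Then
\[
\E\Big\|\sum_{\tau\in S}\bar\eta_\tau\Big\|_2^2\le16\,\E\Big\|\sum_\tau\eta_\tau\Big\|_2^2.
\]
\end{lem}

\begin{proof}
We recall the dual Doob inequality in $L^2$ (compare \cite{J}). Let $Y_k$ be positive random elements of $\M$, let $(\mathcal F_k)$ be an increasing family of $\sigma$-algebras, and let $Z_k=\E[Y_k\mid\mathcal F_k]$. All the traces below are nonnegative, so
\[
\E\Big\|\sum_kZ_k\Big\|_2^2\le2\sum_{k\le l}\E\tr(Z_kZ_l)=2\sum_{k\le l}\E\tr(Z_kY_l)\le2\,\E\tr\Big(\sum_kZ_k\sum_lY_l\Big).
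\]
By the Cauchy-Schwarz inequality, $\E\|\sum Z_k\|_2^2\le4\,\E\|\sum Y_k\|_2^2$.

Order the leaves so that the leaves below any edge form an interval. Let $\mathcal G_\tau$ be generated by the edges on the paths from the root to the leaves $\tau'\le\tau$. Define $\mathcal H_\tau$ in the same way with $\tau'\ge\tau$. The first family increases and the second decreases. The edges common to $\mathcal G_\tau$ and $\mathcal H_\tau$ are exactly those on the path to $\tau$. By independence,
\[
\E\big[\E[\eta_\tau\mid\mathcal G_\tau]\mid\mathcal H_\tau\big]=\E[\eta_\tau\mid\text{edges on the path to }\tau]=1_{\{\tau\in S\}}\bar\eta_\tau.
\]
Now apply the dual Doob inequality twice, the second time in the reverse order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{perc}]
By Theorem \ref{reduction} we may assume that $x_\tau\in\M$, where $\M$ has a finite trace. The map $x\mapsto\frac12\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$ is a real linear isometry for the $L^1$ norms, so we may also assume that the $x_\tau$ are self-adjoint. Write $\E_\eps$ for the average over the signs alone.

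For each outcome of $S$ define
\[
b_\tau=\E_\eps\Big[\eps_\tau\sgn\Big(\sum_{\tau'\in S}\eps_{\tau'}x_{\tau'}\Big)\Big],\qquad\eta_\tau=|b_\tau|\,|x_\tau|^{1/2}\,|b_\tau|.
\]
Then $b_\tau=0$ for $\tau\notin S$, and $\Rad(S)=\sum_\tau\E\tr(b_\tau x_\tau)$. Bessel's inequality gives $\sum_\tau b_\tau^2\le1$, so the row $R=(|b_\tau|)_{\tau\in S}$ is a contraction. Since $\sum\eta_\tau=R\operatorname{diag}(|x_\tau|^{1/2})R^*$, we have $\|\sum\eta_\tau\|_2^2\le\sum_{\tau\in S}\|x_\tau\|_1$. Now use (\ref{adm}), the inequality $\tr(\bar\eta_\tau\bar\eta_{\tau'})\ge0$, and Lemma \ref{doob}:
\begin{equation}\label{energy}
\E\Big\|\sum_{\tau\in\widetilde S}\bar\eta_\tau\Big\|_2^2\le\E\Big\|\sum_{\tau\in S}\bar\eta_\tau\Big\|_2^2\le16A.
\end{equation}

For each outcome of $\widetilde S$ put $X=\sum_{\tau\in\widetilde S}\eps_\tau x_\tau$ and $\rho=\E_\eps|X|$. Then $\E\tr\rho=\Rad(\widetilde S)$. If $\tau\in\widetilde S$, then $x_\tau=\E_\eps[\eps_\tau X]$, and so $\pm x_\tau\le\rho$.

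Fix $\tau$. Lemma \ref{single} applies to $x_\tau,b_\tau,\rho$ for every pair of outcomes with $\tau\in S$ and $\tau\in\widetilde S$. Average independently over the two conditional distributions. By Jensen's inequality,
\[
\E[\tr(b_\tau x_\tau)\mid\tau\in S]\le2\delta\|x_\tau\|_1+2\delta^{-5/4}\|x_\tau\|_1^{1/2}\,\E[\tr(\bar\eta_\tau\rho^{1/2})\mid\tau\in\widetilde S]^{1/2}.
\]
Multiply by $\pi_\tau$ and sum. Two uses of the Cauchy-Schwarz inequality and (\ref{energy}) give
\[
\begin{split}
\Rad(S)&\le2\delta A+2\delta^{-5/4}A^{1/2}\Big(\E\tr\Big(\rho^{1/2}\sum_{\tau\in\widetilde S}\bar\eta_\tau\Big)\Big)^{1/2}\\
&\le2\delta A+4\delta^{-5/4}A^{3/4}\Rad(\widetilde S)^{1/4}.
\end{split}
\]
If $\Rad(\widetilde S)=0$, let $\delta\to0$. Otherwise take $\delta=(\Rad(\widetilde S)/A)^{1/9}$.
\end{proof}

\section{Proof of the weak product theorem}

We now show that the weak product satisfies no inequality of the type in Theorem \ref{perc}.

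\begin{thm}\label{example}
For every $n\ge2$ there are an ordered torus $G_V$, an admissible pair $(S,\widetilde S)$ and functions $h_\tau\in H^2(G_V)$ such that, in the norm $\|\cdot\|_\odot$,
\[
A\le1,\qquad\Rad(S)\ge\frac1{500},\qquad\Rad(\widetilde S)\le\frac{C}{\sqrt{\log n}},
\]
where $C$ is an absolute constant.
\end{thm}

Let us first deduce Theorem \ref{weak}. Given $K$, take $n$ so large that
\[
\Rad(S)>6K\,A^{8/9}\,\Rad(\widetilde S)^{1/9}.
\]
This strict inequality involves finitely many norms. It therefore persists when the $h_\tau$ are replaced by sufficiently close polynomials. By Lemma \ref{transfer}, it persists when these are composed with $\Phi_N$ for large $N$. Let $E\subset\Pol(\T^2)$ be the span of the resulting polynomials. A map $J$ as in Theorem \ref{weak} would contradict Theorem \ref{perc}. Finally, the inclusion $\Pol(\T^2)\subset\Pol(\T^t)$ is an isometry for $\|\cdot\|_\odot$, because setting the extra variables equal to zero is multiplicative and contracts $H^2$ norms. This gives all $t\ge2$.

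The rest of the section proves Theorem \ref{example}.

\subsection{The construction}

Let $V$ consist of the binary words of lengths $1,\dots,n$, together with an extra word $k*$ for each binary word $k$ of length $n$. In both orders, a word precedes its extensions. Two words neither of which extends the other are compared at the first letter where they differ: $0$ comes first in $<_1$, and $1$ comes first in $<_2$.

Let $q\ge20$ be an integer, to be chosen large in terms of $n$. Divide $\T$ into $q$ equal arcs $I_1,\dots,I_q$. The \emph{strips} and \emph{cells} in $\T^2$ are the sets
\[
\{z\bar w\in I_a\}\qquad\text{and}\qquad\{z\bar w\in I_a,\ w\in I_c\}.
\]
Each cell has measure $q^{-2}$, and each strip consists of $q$ cells.

A \emph{node} of level $l\in\{0,\dots,n\}$ is a sequence $\nu=((i_1,C_1),\dots,(i_l,C_l))$, where $i_j\in\{0,1\}$ and $C_j$ is a cell. We write $|\nu|=l$ and $v(\nu)=i_1\cdots i_l$. The nodes form a tree, in which $\nu^-$ denotes the parent of $\nu$. Its set of leaves $\Lambda$ consists of the $(2q^2)^n$ nodes of level $n$. Define functions on $G_V$ by
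\[
m_\nu=\prod_{j=1}^l1_{C_j}(z_{i_1\cdots i_j},w_{i_1\cdots i_j}),\qquad\text{so that}\quad\int m_\nu=q^{-2l}.
\]
For $\tau\in\Lambda$ with $k=v(\tau)$, put
\[
\gamma_k=z_{k*}w_{k*},\qquad h_\tau=m_\tau\gamma_k^2.
\]
The prefixes of $k*$ precede it in both orders, so $m_\tau\gamma_k$ and $h_\tau$ lie in $H^2(G_V)$. Since $h_\tau=(m_\tau\gamma_k)^2$, we have $\|h_\tau\|_\odot\le q^{-2n}$. The $h_\tau$ are orthogonal: they have disjoint supports for the same $k$, and different factors $\gamma_k^2$ otherwise.

We declare nodes \emph{open} by tossing independent fair coins, in two different ways.
\begin{itemize}
\item \emph{By strips.} For each node $\nu$ of level less than $n$, each $i\in\{0,1\}$ and each strip, one coin opens all the children $(\nu,(i,C))$ with $C$ in that strip.
\item \emph{By cells.} Each node of positive level has its own coin.
\end{itemize}
A leaf \emph{survives} if all nodes of positive level on the path to it are open. Let $S$ be the set of survivors for strips, and $\widetilde S$ the set of survivors for cells.

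The set $S$ comes from an independent percolation: insert a vertex for each strip coin, and keep the edges from that vertex to its cells with probability one. In both models $\pi_\tau=2^{-n}$. Two leaves survive together with probability $2^{-r}$, where $r$ is the number of distinct coins on their paths, and $r$ is no larger for strips than for cells. Thus $(S,\widetilde S)$ is admissible. Moreover
\[
A\le(2q^2)^n\,2^{-n}q^{-2n}=1.
\]

\subsection{Selection by strips}

We bound $\Rad(S)$ from below by showing that $\sum_{\tau\in S}\eps_\tau h_\tau$ is usually the symbol of a Hankel form of bounded norm. The induction follows the pattern of \cite{MLZ}.

Give each $U\subset V$ the induced orders. To an analytic character $z^\alpha w^\beta$ of $G_U$ assign two weights:
\[
\begin{array}{c|ccc}
&\alpha=\beta=0&\text{exactly one of }\alpha,\beta\text{ is }0&\alpha\ne0,\ \beta\ne0\\ \hline
\omega(\alpha,\beta)&1&4&20\\
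\omega'(\alpha,\beta)&2&5&20
\end{array}
\]
Let $\|f\|_\omega^2=\sum\omega(\alpha,\beta)|\hat f(\alpha,\beta)|^2$. For $b\in L^\infty(G_U)$, let $N(b)$ be the best constant in
\[
\Big|\int fg\bar b\Big|\le N(b)\|f\|_\omega\|g\|_\omega,\qquad f,g\in\Pol(G_U).
\]
Define $\|f\|_{\omega'}$ and $N'(b)$ in the same way with $\omega'$.

\begin{lem}\label{merge}
Let $U=U_0\cup U_1$, where $U_0$ precedes $U_1$ in $<_1$ and follows it in $<_2$. If $b_i\in L^\infty(G_{U_i})$, then $N'(b_0+b_1)\le\max(N(b_0),N(b_1))$.
\end{lem}

\begin{proof}
Write $\alpha=(\alpha_0,\alpha_1)$ and $\beta=(\beta_0,\beta_1)$ according to the partition. For an analytic character, $\alpha_1$ and $\beta_0$ are nonnegative, since they are the final blocks in their orders.

Consider $\int fg\bar b_0$. Two nonnegative vectors sum to zero only if both vanish. So, after integrating in the $z$ variables of $U_1$, only the terms of $f$ and $g$ with $\alpha_1=0$ remain. For fixed $w$ variables of $U_1$, these terms form analytic polynomials on $G_{U_0}$. Apply the definition of $N(b_0)$, integrate in the fixed variables, and use the Cauchy-Schwarz inequality. The same argument applies to $b_1$ with $z$ and $w$ exchanged. We obtain $|\int fg\bar b_i|\le N(b_i)\|f\|_{\omega_i}\|g\|_{\omega_i}$, with the weights
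\[
\omega_0=1_{\{\alpha_1=0\}}\,\omega(\alpha_0,\beta_0),\qquad\omega_1=1_{\{\beta_0=0\}}\,\omega(\alpha_1,\beta_1).
\]
It remains to check that $\omega_0+\omega_1\le\omega'$. Each weight alone is at most $\omega\le\omega'$. If both are nonzero, then $\alpha_1=\beta_0=0$, and their sum is $\omega(\alpha_0,0)+\omega(0,\beta_1)$. This equals $2$, $5$ and $8$ in the three columns of the table.
\end{proof}

\begin{lem}\label{strip}
Let $U=\{v\}\cup U'$, where $v$ is first in both orders. Let $W\subset\T^2$ be a union of strips of measure $p\le\lambda/2$, where $\lambda\ge1$. Suppose that $b\in L^\infty(G_U)$ vanishes for $(z_v,w_v)\notin W$, and that $N'(b(z_v,w_v,\cdot))\le K$ for $(z_v,w_v)\in W$. Then $N(b)\le\lambda K$.
\end{lem}

\begin{proof}
If $f\in\Pol(G_U)$, then $f(z_v,w_v,\cdot)\in\Pol(G_{U'})$. By the Cauchy-Schwarz inequality it suffices to prove
\[
\int_W\|f(z_v,w_v,\cdot)\|_{\omega'}^2\le\lambda\|f\|_\omega^2.
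\]
Let $\alpha',\beta'$ be the restrictions of the frequencies to $U'$. Split $f$ into four parts according to which of $\alpha',\beta'$ vanish. Both sides are additive over these parts, so we treat them separately.

If $\alpha'\ne0$ and $\beta'\ne0$, both weights equal $20$ and there is nothing to prove.

Suppose that $\alpha'\ne0$ and $\beta'=0$. Write $f=u_0+u_1$, where $u_0$ collects the terms independent of $w_v$. Then $\|f\|_\omega^2=4\|u_0\|_2^2+20\|u_1\|_2^2$. Every section of $W$ has measure $p$, so $\|1_Wu_0\|_2^2=p\|u_0\|_2^2$. The left side is therefore
\[
5\|1_Wf\|_2^2\le5\big(\sqrt p\,\|u_0\|_2+\|u_1\|_2\big)^2\le5\Big(\frac p4+\frac1{20}\Big)\|f\|_\omega^2\le\lambda\|f\|_\omega^2.
\]
The case $\alpha'=0$, $\beta'\ne0$ is symmetric.

Suppose that $\alpha'=\beta'=0$. Then $f=c+u(z_v,w_v)$, where $u$ is an analytic polynomial without constant term. The function $1_W$ has only frequencies of the form $(j,-j)$, so $\int_Wu=0$. Hence
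\[
2\|1_Wf\|_2^2\le2p|c|^2+2\|u\|_2^2\le\lambda\|f\|_\omega^2.\qedhere
\]
\end{proof}

Call an outcome of the strip coins \emph{good} if, for every pair $(\nu,i)$, the proportion of open strips lies between $\frac12(1-\frac1n)$ and $\frac12(1+\frac1n)$. There are at most $2(2q^2)^n$ such pairs. By Hoeffding's inequality each fails with probability at most $2e^{-q/(2n^2)}$. We fix $q$ so large that the outcome is good with probability at least $1/2$.

Fix a good outcome and any signs. For a node $\nu$ with $v=v(\nu)$, we define a function $b_\nu$ of the variables indexed by the proper extensions of $v$. For a leaf, put $b_\tau=\eps_\tau\gamma_{v(\tau)}^2$, so that $N'(b_\tau)\le1$. For the other nodes put
\[
b_\nu=\sum_{i=0}^1\ \sum_{C:\,(\nu,(i,C))\text{ open}}1_C(z_{vi},w_{vi})\,b_{(\nu,(i,C))}.
\]
Apply Lemma \ref{strip} to each inner sum, with $\lambda=1+1/n$, and then Lemma \ref{merge}. By induction, $N'(b_\nu)\le\lambda^{n-|\nu|}$. At the root we obtain $b=\sum_{\tau\in S}\eps_\tau h_\tau$, and so $\|\Gamma_b\|\le20e$.

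Each node of level less than $n$ has at least $q^2(1-1/n)$ open children. Hence $\|b\|_2^2=|S|q^{-2n}\ge(1-1/n)^n\ge1/4$. By (\ref{basic}),
\[
\|b\|_\odot\ge\frac{\|b\|_2^2}{\|\Gamma_b\|}\ge\frac1{80e}.
\]
Therefore $\Rad(S)\ge1/(160e)\ge1/500$.

\subsection{Selection by cells}

Let $h=\sum_{\tau\in\widetilde S}\eps_\tau h_\tau$, so that $\E\|h\|_2^2=1$. We construct a random $\phi\in H^2(G_V)$ which is small in $L^2$ but close to $1$ where $h$ lives. We then use
\begin{equation}\label{split}
\|h\|_\odot\le\|\phi\|_2\|h\|_2+\|(1-\phi)h\|_2,
\end{equation}
which follows from (\ref{basic}).

Let $P$ be the projection of $L^2(\T^2)$ onto the frequencies with both entries strictly positive. The cells are translates of one another, so $\kappa=q^2\|P1_C\|_2^2$ does not depend on the cell $C$. For $1\le j,j'\le q/20$, the argument of $z^jw^{j'}$ varies by at most $3\pi/10$ on $C$, and so $|\widehat{1_C}(j,j')|\ge q^{-2}/2$. It follows that $\kappa\ge1/6400$.

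For a node $\nu=(\nu^-,(i,C))$ of level $l\ge1$, set
\[
\psi_\nu=m_{\nu^-}\cdot(P1_C)(z_{v(\nu)},w_{v(\nu)}).
\]
Then $\psi_\nu\in H^2(G_V)$ and $\|\psi_\nu\|_2^2=\kappa q^{-2l}$. Let $d_\nu=0$ if some proper ancestor of $\nu$ of positive level is closed. Otherwise let $d_\nu=1$ if $\nu$ is open and $d_\nu=-1$ if it is closed. With $H_n=\sum_{l=1}^n1/l$, define
\[
\phi=\sum_{|\nu|\ge1}c_{|\nu|}d_\nu\psi_\nu,\qquad c_l=\frac1{\kappa lH_n}.
\]
The coefficients satisfy
\[
\kappa\sum_lc_l=1,\qquad\kappa\sum_llc_l^2=\frac1{\kappa H_n}.
\]

If $\nu\ne\nu'$ and $|\nu|\ge|\nu'|$, the coin of $\nu$ is independent of all other coins in the product $d_\nu d_{\nu'}$. So the $d_\nu$ are centered and orthogonal, with $\E d_\nu^2=2^{1-|\nu|}$. There are $(2q^2)^l$ nodes of level $l$, whence
\begin{equation}\label{phi}
\E\|\phi\|_2^2=2\kappa\sum_lc_l^2\le\frac2{\kappa H_n}.
\end{equation}

Averaging first over the signs, we have
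\begin{equation}\label{palm}
\E\|(1-\phi)h\|_2^2=\sum_{\tau\in\Lambda}2^{-n}\int m_\tau\,\E\big[|1-\phi|^2\mid\tau\in\widetilde S\big].
\end{equation}
Let $\tau_1,\dots,\tau_n$ be the nodes on the path to $\tau$, and condition on $\tau\in\widetilde S$. Then $d_{\tau_l}=1$. The remaining $d_\nu$ are still centered and orthogonal. Their conditional variances are $2^{j+1-|\nu|}$, where $j=j(\nu,\tau)<|\nu|$ is the level of the last common ancestor of $\nu$ and $\tau$. Thus (\ref{palm}) equals
\[
\sum_\tau2^{-n}\int m_\tau\Big|1-\sum_lc_l\psi_{\tau_l}\Big|^2+\sum_\tau2^{-n}\sum_{\nu\notin\{\tau_l\}}c_{|\nu|}^2\,2^{j+1-|\nu|}\int m_\tau|\psi_\nu|^2=:I+II.
\]

For $I$, use the probability measure with density $q^{2n}m_\tau$. Under it the functions $\psi_{\tau_l}$ are independent. Each has mean $q^2\int_CP1_C=\kappa$ and second moment at most $\kappa$. So $\sum_lc_l\psi_{\tau_l}$ has mean $1$ and variance at most $\kappa\sum c_l^2$. Since $\sum_\tau2^{-n}\int m_\tau=1$, we get $I\le1/(\kappa H_n)$.

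For $II$, fix $\nu$ and $j$, and let $\nu_j$ be the ancestor of $\nu$ at level $j$. The sum of $2^{-n}m_\tau$ over all leaves $\tau$ below $\nu_j$ equals $2^{-j}m_{\nu_j}\le2^{-j}$. There are $|\nu|$ possible values of $j$, and so
\[
II\le\sum_\nu c_{|\nu|}^2\,|\nu|\,2^{1-|\nu|}\|\psi_\nu\|_2^2=2\kappa\sum_llc_l^2=\frac2{\kappa H_n}.
\]

Combining these estimates with (\ref{split}) and (\ref{phi}), we conclude that
\[
\Rad(\widetilde S)\le\frac{\sqrt2+\sqrt3}{\sqrt{\kappa H_n}}\le\frac C{\sqrt{\log n}}.
\]
This proves Theorem \ref{example}, and with it Theorem \ref{weak}.

\section{Proof of the main theorem}

We first dualize Theorem \ref{weak}. We then reduce the commutators to Hankel forms.

\subsection{Hankel forms}

The statement about $\Hank_t$ is contained in the following lemma.

\begin{lem}\label{nolift}
Let $t\ge2$, let $\Alg$ be a $C^*$-algebra, and let $Q:\Alg\to\Hank_t$ be bounded and linear. There is no constant $C$ such that every $\Gamma_\beta$ with $\beta\in\Pol(\T^t)$ equals $Qa$ for some $a$ with $\|a\|\le C\|\Gamma_\beta\|$.
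\end{lem}

\begin{proof}
Suppose that $C$ exists. Define $J:\Pol(\T^t)\to\Alg^*$ by $(Jh)(a)=(Qa)(h,1)$. Then $\|Jh\|\le\|Q\|\,\|h\|_\odot$, and (\ref{norming}) gives $\|h\|_\odot\le C\|Jh\|$. Since $\Alg^*$ is the predual of the von Neumann algebra $\Alg^{**}$, this contradicts Theorem \ref{weak}.
\end{proof}

\subsection{Iterated commutators}

If $\B$ were a quotient of a $C^*$-algebra under a map $Q$, then the map $\Pi Q$, with $\Pi$ as in the next lemma, would contradict Lemma \ref{nolift}. So this lemma completes the proof of Theorem \ref{main}.

\begin{lem}\label{restrict}
There is a bounded linear map $\Pi:\B\to\Hank_t$ with the following property. For each $\beta\in\Pol(\T^t)$ there is a bounded function $b$ with $\Pi b=\Gamma_\beta$ and $\|b\|_\B\lesssim\|\Gamma_\beta\|$.
\end{lem}

\begin{proof}
For each $j$ choose $T_j\in\mathcal T_j$, with multiplier $m_j$, and a unit vector $e_j$ such that $a_j=m_j(e_j)-m_j(-e_j)\ne0$. Write points of $\R^{d_1}\times\dots\times\R^{d_t}$ as $(x,x')$, where $x\in\R^t$ consists of the coordinates along the $e_j$ and $x'$ of the orthogonal coordinates. If all $d_j=1$, the variable $x'$ is simply omitted.

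\emph{Step 1: products of functions with spectra in cones.} The bilinear form of the commutator with $T_1,\dots,T_t$ is $\langle b,\Psi(F,G)\rangle$, where $\Psi$ is the bilinear Fourier multiplier with symbol
\[
\prod_{j=1}^t\big(m_j(\xi_j)-m_j(-\eta_j)\big).
\]
For $\xi_j,\eta_j$ in a narrow open cone about $e_j$, we can write
\[
m_j(\xi_j)-m_j(-\eta_j)=a_j\big(1-u_j(\xi_j)-v_j(\eta_j)\big),\qquad|u_j|,|v_j|\le\tfrac14,
\]
with $u_j,v_j$ smooth. The reciprocal of this factor is $a_j^{-1}\sum_{k,l}\binom{k+l}{k}u_j(\xi_j)^kv_j(\eta_j)^l$. The series converges with all derivatives on compact subsets of the cones, and $\sum\binom{k+l}k4^{-k-l}=2$.

Let $F,G$ be Schwartz functions with compact spectra in the product of these cones. Multiplying the $t$ series expresses $FG$ as a sum, convergent in the Schwartz topology, of terms $\Psi(F_k,G_k)$ with $\sum\|F_k\|_2\|G_k\|_2\lesssim\|F\|_2\|G\|_2$. Hence
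\begin{equation}\label{cone}
|\langle b,FG\rangle|\lesssim\|b\|_\B\|F\|_2\|G\|_2.
\end{equation}

\emph{Step 2: the map $\Pi$.} Let $\chi$ be a real Schwartz function of $x'$ with compact spectrum and $\|\chi\|_2=1$. Let $\chi_R$ be the multiple of $\chi(\cdot/R)$ by the positive constant that gives it $L^2$ norm one. Let $f,g$ be Schwartz functions on $\R^t$ with compact spectra in $(0,\infty)^t$. For large $R$, (\ref{cone}) applies to $f\otimes\chi_R$ and $g\otimes\chi_R$. Fix a free ultrafilter $\mathcal U$ on the positive integers and put
\[
B_b(f,g)=\lim_{R\to\mathcal U}\langle b,fg\otimes\chi_R^2\rangle.
\]
This form depends linearly on $b$. It extends, with norm $\lesssim\|b\|_\B$, to the space $H^2(\R^t)$ of $L^2$ functions with spectrum in $[0,\infty)^t$.

Clearly $B_b(e^{isx_j}f,g)=B_b(f,e^{isx_j}g)$ for $s\ge0$. Since
\[
\theta_j(x):=\frac{x_j-i}{x_j+i}=1-2\int_0^\infty e^{-s}e^{isx_j}\,ds,
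\]
we also have $B_b(\theta_jf,g)=B_b(f,\theta_jg)$. The Cayley transform
\[
\mathcal Cf=f(\theta_1,\dots,\theta_t)\prod_{j=1}^t\frac1{\sqrt\pi\,(x_j+i)}
\]
is unitary from $H^2(\T^t)$ onto $H^2(\R^t)$ and carries multiplication by $z_j$ to multiplication by $\theta_j$. So $(\Pi b)(f,g)=B_b(\mathcal Cf,\mathcal Cg)$ is a bounded Hankel form, and $\Pi$ is bounded and linear.

\emph{Step 3: the lifts.} Given $\beta\in\Pol(\T^t)$, let
\[
b(x,x')=\overline{\theta_1\cdots\theta_t\,\beta(\theta_1,\dots,\theta_t)}.
\]
This bounded function does not depend on $x'$, so $B_b(f,g)=\int_{\R^t}bfg$. A change of variables gives $\Pi b=\Gamma_\beta$.

Let $P_j$ be the projection onto positive frequencies in $x_j$. As $b$ is antianalytic in each variable, $P_jM_b(1-P_j)=0$. Thus, on $L^2(\R^t)$,
\[
[\ldots[M_b,P_1],\ldots,P_t]=\prod_j(1-P_j)\ M_b\ \prod_jP_j,
\]
and this operator has norm $\|\Gamma_\beta\|$.

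Now take any operators from the families $\mathcal T_j$, with multipliers $\tilde m_j$, and apply the Fourier transform in $x'$. For almost every $\xi'$ the commutator becomes an iterated commutator on $\R^t$ with the one-dimensional multipliers $\mu_j(s)=\tilde m_j(se_j+\xi_j')$. Their total variations are bounded uniformly in $\xi'$. Indeed, the direction of $se_j+\xi_j'$ runs once through a half circle if $d_j\ge2$, and $\mu_j$ has at most one jump if $d_j=1$. The operator with multiplier $\mu_j$ is
\[
\mu_j(-\infty)\,I+\int_\R e^{isx_j}P_je^{-isx_j}\,d\mu_j(s).
\]
The identity does not contribute to the commutator, and modulations commute with $M_b$. By the triangle inequality, $\|b\|_\B\lesssim\|\Gamma_\beta\|$.
\end{proof}

\subsection{Proof of Corollary \ref{cor}}

A quotient of a quotient is a quotient. So for (a) it suffices to note that each listed space is a quotient of a $C^*$-algebra. This is trivial for $B(\ell^2)$. The space $L^\infty(\mu;\ell^2)$ is the first column of $L^\infty(\mu)\bar\otimes B(\ell^2)$. Product $BMO$ is the dual of product $H^1$ \cite{CF}, which the square function embeds in an $L^1$ space with values in a separable Hilbert space. By the Hahn-Banach theorem, product $BMO$ is then a quotient of a space $L^\infty(\ell^2)$. The Hankel operators in one variable with operator entries form a quotient of $L^\infty(\T)\bar\otimes B(\ell^2)$ by Page's theorem \cite{P}.

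Part (b) follows from Theorem \ref{weak}, since $L^1(\mu;S^1)$ is the predual of $L^\infty(\mu)\bar\otimes B(\ell^2)$. \qed

\end{document}
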